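\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Regularity of Homogenized Boundary Data\\
for Elliptic Systems with Bounded Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the homogenized Dirichlet data and first-order Neumann data of periodic
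elliptic systems in divergence form, without any smoothness assumption on the
coefficients. Their regularity is governed by the sector angle $\vt$ of the
coefficient matrix. If $\vt<\pi/4$, and hence for every symmetric system, the
homogenized data are Lipschitz continuous. If $\vt\ge\pi/4$, they are H\"older
continuous of every order below $2-4\vt/\pi$. Examples show that neither the
threshold $\pi/4$ nor the exponent $2-4\vt/\pi$ can be increased.

\medskip
\noindent{\it MSC2020:} 35B27, 35J57, 74Q05.

\medskip
\noindent{\it Keywords:} Homogenization; Boundary Layers; Measurable Coefficients.
\end{abstract}

\section{Introduction}

Let $d\ge2$, $m\ge 1$ and $\cL_\e=-\dv(A(x/\e)\nabla)$, where
$A=(a_{ij}^{\alpha\beta})$, with $1\le i,j\le d$ and $1\le\alpha,\beta\le m$, is
real and measurable. Our only standing assumptions are:
\begin{itemize}
\item Ellipticity: for some $\lambda>0$ and all $\xi\in\mathbb C^{m\times d}$,
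\begin{equation}\label{ell}
\operatorname{Re}(A\xi\cdot\bar\xi)\ge\lambda|\xi|^2
\quad\text{and}\quad |A\xi|\le\lambda^{-1}|\xi|\quad\text{a.e.};
\end{equation}
\item Periodicity:
\begin{equation}\label{per}
A(\cdot+k)=A\quad\text{for } k\in\Z^d .
\end{equation}
\end{itemize}
The \emph{sector angle} $\vt(A)\in[0,\pi/2)$ is the least $\vt$ such that
\[
|\operatorname{Im}(A\xi\cdot\bar\xi)|\le\tan\vt\,\operatorname{Re}(A\xi\cdot\bar\xi)
\quad\text{a.e., for all }\xi\in\mathbb C^{m\times d}.
\]
It vanishes exactly when $A=A^*$, where $a^{*\alpha\beta}_{ij}=a_{ji}^{\beta\alpha}$.

Let $\Omega$ be a bounded smooth domain whose outward normal $n(x)$ is
irrational, that is, $n(x)\notin\R\Z^d$, for a.e.\ $x\in\partial\Omega$. Every
smooth strictly convex domain has this property. We consider the Dirichlet problem
\begin{equation}\label{DP}
\cL_\e u_\e=0\ \text{ in }\Omega,\qquad u_\e=f(x,x/\e)\ \text{ on }\partial\Omega,
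\end{equation}
and the Neumann problem, normalized by $\int_\Omega u_\e=0$,
\begin{equation}\label{NP}
\cL_\e u_\e=0\ \text{ in }\Omega,\qquad
n\cdot A(x/\e)\nabla u_\e=T_{ij}\cdot\nabla\{g_{ij}(x,x/\e)\}\ \text{ on }\partial\Omega.
\end{equation}
Here $T_{ij}=n_ie_j-n_je_i$, and $f$, $g_{ij}$ are smooth on
$\partial\Omega\times\T^d$. As $\e\to0$, the matrix $A$ is replaced by the
homogenized matrix $\widehat A$, and $f$, $g$ are replaced by functions
$\overline f$, $\overline g$ on $\partial\Omega$, the homogenized data. For
smooth $A$ and strictly convex $\Omega$ this is due to G\'erard-Varet and Masmoudi
\cite{GM12} for \eqref{DP}, and to Shen and Zhuge \cite{SZ18} for \eqref{NP}. In
Section 2 we check that it remains true in the present setting.

The regularity of $\overline f$ and $\overline g$ has been studied for smooth
coefficients. After successive improvements in \cite{GM12,AKMP,SZ18}, Shen and
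Zhuge \cite{SZ20} proved that $\overline f,\overline g\in W^{1,p}(\partial\Omega)$
for every $p<\infty$. Their bounds depend on $\|A\|_{C^k}$ with $k=k(d,p)$, so they
give no information on a composite made of two materials. Our purpose is to reach
$p=\infty$ and to remove the smoothness of $A$, as far as this is possible.

\begin{theorem}[Dirichlet and Neumann Data]\label{main}
Suppose that $A$ satisfies \eqref{ell} and \eqref{per}, and that
$\vt(A)\le\vt<\pi/2$. Let
\[
0<\beta\le1\quad\text{and}\quad\beta<2-\frac{4\vt}{\pi}.
\]
Then
\begin{equation}\label{main-est}
\begin{aligned}
\|\overline f\|_{C^{0,\beta}(\partial\Omega)}&\le C\|f\|_{C^{0,\beta}(\partial\Omega;H^1(\T^d))},\\
\|\overline g\|_{C^{0,\beta}(\partial\Omega)}&\le C\|g\|_{C^{0,\beta}(\partial\Omega;H^1(\T^d))},
\end{aligned}
\end{equation}
with $C=C(d,m,\lambda,\vt,\beta,\Omega)$. In particular,
$\overline f,\overline g\in W^{1,\infty}(\partial\Omega)$ whenever $\vt(A)<\pi/4$.
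\end{theorem}

One might expect a Lipschitz estimate for all bounded measurable systems. This is
false, and the restriction on $\beta$ is the right one.

\begin{theorem}[Sharpness]\label{sharp}
Let $d\ge2$, $m=3$, $\pi/4<\vt<\pi/2$ and $2-4\vt/\pi<\beta\le1$. Let $\Omega$ be
the unit ball. There exist $A$ satisfying \eqref{ell}, \eqref{per} and
$\vt(A)<\vt$, and $f=f(y)\in C^\infty(\T^d)$, such that
$\overline f\notin C^{0,\beta}(\partial\Omega)$. The same statement holds for the
Neumann data.
\end{theorem}

Thus, for $0<\beta\le1$ and $0<\vt<\pi/2$, the homogenized data of all systems with
$\vt(A)<\vt$ belong to $C^{0,\beta}$ \emph{if and only if} $\beta\le2-4\vt/\pi$. We
do not decide the borderline case $\beta=2-4\vt(A)/\pi$, nor whether the
restriction on the angle is needed when $m\le2$. It is not needed for continuous
coefficients.

\begin{theorem}[Continuous Coefficients]\label{cont}
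If $A$ is continuous and satisfies \eqref{ell} and \eqref{per}, then
\eqref{main-est} holds with $\beta=1$, and $C$ depends only on $d,m,\lambda,\Omega$
and the modulus of continuity of $A$. If $A$ is Lipschitz, then $H^1(\T^d)$ may in
addition be replaced by $L^2(\T^d)$, with $C$ depending on $\|\nabla A\|_\infty$.
\end{theorem}

The last assertion contains Theorems 1.1 and 1.2 of \cite{SZ20}, with $p=\infty$ and
one derivative of $A$. For measurable coefficients the $L^2$ norm does not suffice
in general (Remark \ref{noL2}).

Among related works, Aleksanyan \cite{Al} treats smooth layered media. Feldman and
Zhang \cite{FZ} obtain H\"older continuity of any order less than $1/d$ for $C^5$
coefficients, by analyzing the limits at rational normals. Recently Moskow
\cite{Mo} derived a Riccati equation on the period cell from which $\overline f$ can
be computed when the coefficient is smooth and scalar.

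Let us describe the proof. The argument of \cite{SZ20} uses the Lipschitz estimates
of Avellaneda and Lin and interpolation between high Sobolev norms. Neither is
available here. We lift the half-space problems to $\T^d\times(0,\infty)$ as in
\cite{GM11,GM12}, in the coordinates, also used in \cite{Mo}, in which the
coefficients do not depend on the depth $t$. Let $Y$ be the gradient of the lifted
solution with datum $\phi$, extended by zero to $t<0$. Our key estimate states that
if $\vt(A)<\pi/4$, then
\begin{equation}\label{key}
\int_\R\|Y(\cdot,t+h)-Y(\cdot,t)\|_{L^2(\T^d)}\,dt\le C|h|^{b}\|\phi\|_{H^1(\T^d)}
\quad\text{for some }b>\tfrac12,
\end{equation}
uniformly in the normal. The change of the homogenized data under a change of normal
is a pairing of $Y$ with the $t$-derivative of an adjoint solution. As in Young's
theory of integration \cite{Yo}, this pairing is bounded because $2b>1$.

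A shift in $t$ amounts to a parallel displacement of the boundary. For symmetric
systems the energy is monotone under such displacements (compare \cite{Sa}). In
Section 3 we extend the resulting estimate to other angles by complex interpolation,
and we double its exponent by a localized duality argument. Section 4 treats large
$t$ by Fourier analysis and completes the proof of \eqref{key}. Theorems \ref{main}
and \ref{cont} are proved in Section 5. The examples of Section 6 are built from an
anisotropic version of the corner singularity of Kenig, Koch, Pipher and Toro
\cite{KKPT}; see also \cite{DK}.

Repeated indices are summed. For $v\in\R^d$ and $Y=(Y_i^\alpha)$ we write
$v\cdot Y=(v_iY_i^\alpha)\in\R^m$, and $v\otimes q=(v_iq^\alpha)$ for $q\in\R^m$. The
two boundary conditions are treated together and are referred to as cases (D) and (N).

\section{Half-space problems and homogenized data}

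Fix $n\in\bS^{d-1}$. Let $X=\T^d\times(0,\infty)$, $\overline X=\T^d\times[0,\infty)$, and
\[
D=D_n=\nabla_\theta-n\,\partial_t,\qquad(\cR\Phi)_i=D_j(\Phi_{ij}-\Phi_{ji}).
\]
If $u(x)=V(x,-x\cdot n-s)$, then $\nabla u=DV$. Since $D\cdot\cR\Phi=0$ and
$n\cdot\cR\Phi=T_{ij}\cdot\nabla_\theta\Phi_{ij}$, we have, for
$\Phi\in C_c^\infty(\overline X)$,
\begin{equation}\label{ibp}
\int_X\cR\Phi\cdot DW=\int_{\T^d\times\{0\}}(T_{ij}\cdot\nabla_\theta\Phi_{ij})\cdot W .
\end{equation}
Let $\cH_n$ and $\cH_n^0$ be the closures in $L^2(X)$ of $DC_c^\infty(\overline X)$ and
$DC_c^\infty(X)$, respectively.

\begin{lemma}\label{curl}
A field $Y\in L^2(X)$ lies in $\cH_n$ if and only if $\int_XY\cdot\cR\Phi=0$ for all
$\Phi\in C_c^\infty(X)$. It lies in $\cH_n^0$ if and only if this holds for all
$\Phi\in C_c^\infty(\overline X)$.
\end{lemma}

\begin{proof}
Necessity follows from \eqref{ibp}. For sufficiency it is enough to treat one mode
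$Y=e^{2\pi ik\cdot(\theta+tn)}y(t)$. With $k'=k-(k\cdot n)n$, the hypothesis reads
$(2\pi ik'-n\partial_t)\wedge y=0$. It holds on $(0,\infty)$ in the first case, and on
$\R$, after extension by zero, in the second. If $k'\ne0$, then
$y=2\pi ik'\otimes v-n\otimes v'$, where $v=k'\cdot y/(2\pi i|k'|^2)$. So $v$ belongs to
$H^1(0,\infty)$, respectively $H^1_0(0,\infty)$, and we approximate $v$. If $k'=0$, then
$y=n\otimes w$ with $w\in L^2$, and derivatives of functions in $C_c^\infty(0,\infty)$
are dense in $L^2(0,\infty)$.
\end{proof}

Fix a smooth $\eta(t)$ with $\eta=1$ near $0$ and $\eta=0$ for $t\ge1$. A datum is a
function $\phi\in H^1(\T^d;\R^m)$ in case (D), and a family $\phi=(\phi_{ij})$ of such
functions in case (N). By the Lax--Milgram theorem there is a unique
$Y=Y[\phi]\in L^2(X)$ such that
\begin{equation}\label{Y}
\begin{aligned}
&\text{(D)}&&Y-D(\eta\phi)\in\cH_n^0,&&AY\perp\cH_n^0,\\
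&\text{(N)}&&Y\in\cH_n,&&AY-\cR(\eta\phi)\perp\cH_n .
\end{aligned}
\end{equation}
It satisfies $\|Y\|_{L^2(X)}\le C\|\phi\|_{H^1}$. Let $Y^*[\psi]$ be the corresponding
field for $A^*$. Define
\begin{equation}\label{E}
E_n(\phi,\psi)=\int_XAY[\phi]\cdot Y^*[\psi]=
\begin{cases}\int_XAY[\phi]\cdot D(\eta\psi)&\text{in case (D)},\\
\int_XY[\phi]\cdot\cR(\eta\psi)&\text{in case (N)}.\end{cases}
\end{equation}

\begin{lemma}\label{limit}
Suppose that $n_j\to n$ and $A_j\to A$ a.e., where all $A_j$ satisfy \eqref{ell} and
\eqref{per}. Then the fields $Y_j[\phi]$ converge weakly in $L^2(X)$ to $Y[\phi]$, and the
forms \eqref{E} converge.
\end{lemma}

\begin{proof}
By Lemma \ref{curl}, every weak limit point satisfies \eqref{Y}.
\end{proof}

We use one result from the smooth theory, proved in \cite[Propositions 2.1 and 2.6]{GM12}
and \cite[Proposition 3.6]{SZ18} and restated in \cite[Lemmas 2.3 and 3.1]{SZ20}. Call $n$
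\emph{Diophantine} if $|k-(k\cdot n)n|\ge c|k|^{-2}$ for some $c>0$ and all
$k\in\Z^d\setminus\{0\}$. Almost every $n$ is Diophantine.

\begin{lemma}\label{smooth}
If $A$ and $\phi$ are smooth and $n$ is Diophantine, then $Y[\phi]=DV$, where
$V\in C^\infty(\overline X)$ and all its derivatives decay faster than any power of $t$. In
case (D), $V(\cdot,0)-\phi$ is constant.
\end{lemma}

This lemma only serves to justify computations. None of our constants depend on the bounds
in it.

We now define the homogenized data. For $p\in\R^{m\times d}$ let $\chi_p\in H^1(\T^d)$ be the
mean-zero solution of $\dv A^*(p+\nabla\chi_p)=0$, and put $P=p+\nabla\chi_p$. Then
\[
A^*P=\widehat A^*p+\cR\sigma_p,\qquad
(\sigma_p)_{ij}=\partial_j\Delta^{-1}(A^*P-\widehat A^*p)_i\in H^1(\T^d).
\]
In case (D), define $\mu(n,\phi)\in\R^m$ by
\begin{equation}\label{mu}
(n\cdot\widehat A^*p)\cdot\mu(n,\phi)=\int_{\T^d}(n\cdot A^*P)\cdot\phi-E_n(\phi,\chi_p)
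\quad\text{for all }p=n\otimes q .
\end{equation}
In case (N), define $M\in\R^{m\times d}$ and $\nu_{jk}(n,\phi)\in\R^m$ by
\begin{equation}\label{nu}
M\cdot p=\int_{\T^d}(T_{ij}\cdot P)\cdot\phi_{ij}+E_n(\phi,\sigma_p)\ \text{ for all }p,\qquad
\nu^\gamma_{jk}=M_k^\beta h^{\beta\alpha}n_i\widehat a_{ij}^{*\alpha\gamma},
\end{equation}
where $(h^{\alpha\beta})$ is the inverse of $(\widehat a_{ij}^{*\alpha\beta}n_in_j)$. Up to
notation these are the formulas of \cite{AKMP} and \cite{SZ18}. We set
\begin{equation}\label{bar}
\overline f(x)=\mu(n(x),f(x,\cdot)),\qquad\overline g_{ij}(x)=\nu_{ij}(n(x),g(x,\cdot)).
\end{equation}

Call $p$ \emph{admissible} if $p=n\otimes q$ in case (D), and if $n\cdot\widehat A^*p=0$ in
case (N). In the latter case $(T_{jk}\cdot p)\cdot\nu_{jk}=M\cdot p$. For admissible $p$ put
$\cW_p=P-Y^*[\chi_p]$ in case (D), and $\cW_p=P-Y^*[\sigma_p]$ in case (N). After an
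integration by parts, \eqref{mu} and \eqref{nu} give, respectively,
\begin{equation}\label{dual}
\int_XA^*\cW_p\cdot D(\eta\phi)=(n\cdot\widehat A^*p)\cdot\mu,\qquad
\int_X\cW_p\cdot\cR(\eta\phi)=-(T_{ij}\cdot p)\cdot\nu_{ij}.
\end{equation}
Moreover, $\cW_p$ is the only field $\cW\in P+L^2(X)$ such that
\begin{equation}\label{char}
\text{(a)}\ \int_X\cW\cdot\cR\Phi=0,\qquad\text{(b)}\ \int_XA^*\cW\cdot D\Phi=0
\end{equation}
for all $\Phi\in C_c^\infty(X)$, and such that (a) in case (D), or (b) in case (N), holds for
all $\Phi\in C_c^\infty(\overline X)$. This follows from Lemma \ref{curl} and \eqref{Y}.
Indeed, in case (D), $P-D(\eta\chi_p)$ is $D$ applied to $-tq+(1-\eta)\chi_p$, which vanishes
at $t=0$. In case (N), $A^*P-\cR(\eta\sigma_p)$ is divergence free with zero normal component
at $t=0$.

\begin{theorem}\label{hom}
The solutions of \eqref{DP} and \eqref{NP} converge in the sense of distributions to the
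solutions, defined by transposition, of the corresponding problems for $\widehat A$ with the
data \eqref{bar}.
\end{theorem}

\begin{proof}
We use two-scale convergence at the boundary, in the spirit of \cite{AC}. Let $\delta(x)$ be
the distance to $\partial\Omega$ and $\pi(x)$ the nearest boundary point. For
$\Phi(x,\theta,t)$ on $\partial\Omega\times\overline X$ put
$\Phi^\e(x)=\Phi(\pi(x),x/\e,\delta(x)/\e)$. If $\Phi=\Phi_1(x,t)\Phi_2(\theta)$, with
$\Phi_1$ continuous and compactly supported and $\Phi_2\in L^1(\T^d)$, then
\begin{equation}\label{equi}
\e^{-1}\int_\Omega\Phi^\e\longrightarrow\int_{\partial\Omega}\int_X\Phi .
\end{equation}
Indeed, the left side is $O(\|\Phi_2\|_{L^1})$, so we may take
$\Phi_2=e^{2\pi ik\cdot\theta}$. For $k\neq0$ the critical set of $x\mapsto k\cdot x$ on
$\partial\Omega$ is null. The image of surface measure under this map is therefore absolutely
continuous, and the Riemann--Lebesgue lemma applies.

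Let $\varphi\in C^\infty(\overline\Omega;\R^m)$, with mean zero in case (N). Let $v_\e$ solve
$\cL_\e^*v_\e=\varphi$ with the homogeneous boundary condition, and let $v_0$ be the
homogenized solution. By the classical corrector estimate (see \cite[Chapter 3]{Sh}),
$r_\e=\nabla v_\e-P(x/\e)$, where $p=\nabla v_0(x)$, satisfies
$\|r_\e\|_{L^2(\Omega)}\le C\e^{1/2}$. By \eqref{equi} and the Cauchy--Schwarz inequality,
there are a subsequence and $r\in L^2(\partial\Omega\times X)$ such that
\[
\e^{-1}\int_\Omega\nabla v_\e\cdot\Phi^\e\longrightarrow
\int_{\partial\Omega}\int_X(P+r)\cdot\Phi
\]
for all finite sums of products as above with $\Phi_2\in L^2(\T^d)$. For smooth $\Phi$ we have
$\e\nabla\Phi^\e=(D\Phi)^\e+O(\e)$. Testing the equation for $v_\e$ and the identity
$\operatorname{curl}\nabla v_\e=0$ with $\Phi^\e$, we find that $P+r$ satisfies
\eqref{char}, including the boundary condition, for a.e.\ $x\in\partial\Omega$. Since
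$p=\nabla v_0(x)$ is admissible, $P+r=\cW_p$. By \eqref{dual}, in case (D),
\[
\int_\Omega u_\e\cdot\varphi=o(1)-\int_\Omega A^*(x/\e)\nabla v_\e\cdot\nabla(\eta f)^\e
\longrightarrow-\int_{\partial\Omega}(n\cdot\widehat A^*\nabla v_0)\cdot\overline f,
\]
and in case (N),
\[
\int_\Omega u_\e\cdot\varphi
=\int_\Omega\partial_j(\eta g_{ij}-\eta g_{ji})^\e\cdot\partial_iv_\e
\longrightarrow-\int_{\partial\Omega}(T_{ij}\cdot\nabla v_0)\cdot\overline g_{ij}.
\]
These limits define the homogenized solutions by transposition.
\end{proof}

For the examples we need to know that $\mu$ is the mean boundary layer tail for every $n$,
rational or not. In case (D) we have $Y[\phi]=DV$ and $V(\cdot,0)=\phi$, where
\[
V(\theta,t)=\phi(\theta+tn)-\int_0^tn\cdot Y(\theta+\tau n,t-\tau)\,d\tau .
\]
Note that $\|V(\cdot,t)\|_{L^2}\le C(1+t)^{1/2}$.

\begin{lemma}\label{tail}
For every $n\in\bS^{d-1}$,
$\displaystyle\mu(n,\phi)=\lim_{T\to\infty}\frac1T\int_T^{2T}\!\!\int_{\T^d}V\,d\theta\,dt$.
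\end{lemma}

\begin{proof}
Write $\cW_p=DW$, where $W(\cdot,0)=0$ and $\|W(\cdot,t)+tq\|_{L^2}\le C(1+t)^{1/2}$. Let
$\eta_T$ equal $1$ on $[0,T]$, vanish on $[2T,\infty)$, and be linear in between. We may
replace $\eta\phi$ by $\eta_TV$ in \eqref{dual}. Subtracting $\int_XAY\cdot D(\eta_TW)=0$ gives
\[
(n\cdot\widehat A^*p)\cdot\mu=\frac1T\int_T^{2T}\!\!\int_{\T^d}
\big\{(n\cdot A^*\cW_p)\cdot V-(n\cdot AY)\cdot W\big\}.
\]
The mean of $n\cdot AY$ over $\T^d$ is constant and square integrable in $t$, hence zero. So
$W$ may be replaced by $W+tq$, and the second term tends to $0$. In the first term,
$n\cdot A^*\cW_p$ is the sum of $n\cdot\widehat A^*p$, of
$T_{ij}\cdot\nabla(\sigma_p)_{ij}$, and of a function in $L^2(X)$. The last two contribute
$o(1)$; for the middle one, integrate by parts and use
$T_{ij}\cdot\nabla_\theta V=T_{ij}\cdot Y\in L^2(X)$.
\end{proof}

\section{Estimates near the boundary}

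In this section and the next we assume one of the following conditions:
\begin{itemize}
\item[(H1)] $\vt(A)\le\vt$, where $0<\vt<\pi/4$;
\item[(H2)] $|A(x)-A(y)|\le\e_0$ whenever $|x-y|\le r_0$.
\end{itemize}
Here $r_0>0$ is arbitrary, and $\e_0=\e_0(d,m,\lambda)$ is chosen below. Under (H2) we put
$\vt=\arctan\lambda^{-2}$, so that again $\vt(A)\le\vt$. Constants depend only on $d,m,\lambda$,
and on $\vt$ or $r_0$. We extend $Y$ by zero to $t<0$ and write
$\Delta_hY(\theta,t)=Y(\theta,t+h)-Y(\theta,t)$.

\begin{theorem}\label{near}
There exist $a\in(1/2,1)$ and $\delta>0$ such that for all $n\in\bS^{d-1}$, all $0<h,r\le1$ and
all $\phi$ with $\|\phi\|_{H^1}\le1$,
\begin{equation}\label{near-est}
\|Y\|_{L^2(0<t<r)}\le Cr^\delta,\qquad\|\Delta_hY\|_{L^2(t>r)}\le C(h/r)^a .
\end{equation}
\end{theorem}

We begin with an interpolation lemma of Stein type. Condition \eqref{ell} and the sector angle
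also make sense for complex coefficients.

\begin{lemma}\label{interp}
Let $0\le\vt_0<\vt<\pi/2$ and $0<\tau<(\pi/2-\vt)/(\pi/2-\vt_0)$. There is
$\lambda'=\lambda'(\lambda,\vt_0,\vt,\tau)>0$ with the following property. Let $F(B)$ take values
in a Hilbert space and depend holomorphically on the complex elliptic coefficient
$B\in L^\infty$. Suppose that $\|F(B)\|\le M_1$ whenever $B$ satisfies \eqref{ell} with constant
$\lambda'$, and that $\|F(B)\|\le M_0\le M_1$ if in addition $\vt(B)\le\vt_0$. Then
$\|F(A)\|\le M_0^\tau M_1^{1-\tau}$ whenever $A$ satisfies \eqref{ell} and $\vt(A)\le\vt$.
\end{lemma}

\begin{proof}
Let $A_0$ be the Hermitian part of $A$. Then $A=A_0^{1/2}(I+i\tan\Theta)A_0^{1/2}$, where $\Theta$
is Hermitian and $|\Theta|\le\vt$. Put
\[
A_z=A_0^{1/2}(\cos\Theta)^{-1}e^{iz\Theta}A_0^{1/2},
\]
so that $A_1=A$. The middle factor is normal, with eigenvalues in the sector
$|\arg|\le\vt\,|\operatorname{Re}z|$. Consider the rectangle
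$\vt_0/\vt\le\operatorname{Re}z\le x_1$, $|\operatorname{Im}z|\le y_1$, where
$1<x_1<\pi/(2\vt)$. On it $A_z$ is uniformly elliptic, and on its left side $\vt(A_z)\le\vt_0$.
As $x_1\to\pi/(2\vt)$ and $y_1\to\infty$, the harmonic measure of the left side at $z=1$ tends to
$(\pi/2-\vt)/(\pi/2-\vt_0)$. Choose the rectangle so that this measure exceeds $\tau$, and use the
subharmonicity of $\log\|F(A_z)\|$.
\end{proof}

The next three lemmas do not use periodicity. Let $\Sigma$ be a product of $d-1$ circles, each of
length at least $4$, and let $A$ be defined on $\cC=\Sigma\times\R$. The last coordinate is called
$z$, and $\cC_s=\{z>s\}$. \emph{No constant will depend on $\Sigma$.} Let $\cV_s$ be the space of
functions $v$ with $\nabla v\in L^2(\cC_s)$, subject to $v=0$ on $\{z=s\}$ in case (D). Given
$G\in L^2(\cC)$, let $w_s\in\cV_s$ solve
\begin{equation}\label{ws}
\int_{\cC_s}(A\nabla w_s-G)\cdot\nabla v=0\quad\text{for all }v\in\cV_s .
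\end{equation}

Divide $\Sigma$ into congruent boxes $S$ with sides between $1$ and $2$. The sets
$Q=S\times(i,i+1)$, $i=0,1,\dots$, are called \emph{cells}, and those with $i\ge3$ \emph{upper
cells}. Let $v_Q$ be the mean of $v$ over $Q$. To localize \eqref{ws} we add a zero-order term
that involves only these means. For $0\le s\le2$ let $u_s\in\cV_s\cap H^1(\cC_s)$ solve
\begin{equation}\label{mass}
\mathcal B_s(u_s,v):=\int_{\cC_s}A\nabla u_s\cdot\nabla v+\sum_{Q\text{ upper}}(u_s)_Q\cdot v_Q
=\int_{\cC_s}G\cdot\nabla v+\sum_{Q\text{ upper}}c_Q\cdot v_Q
\end{equation}
for all $v\in\cV_s\cap H^1(\cC_s)$. By Poincar\'e's inequality, $\mathcal B_s$ is coercive on
$H^1(\cC_s)$. In the three lemmas, $0<h\le1/4$.

\begin{lemma}\label{strip}
If $0<1/q<1/2-\vt/\pi$ and $\|G\|_{L^2}+\|c\|_{\ell^2}\le1$, then
\[
\int_0^2\|\nabla u_s\|^q_{L^2(s<z<s+2h)}\,ds\le C_q\,h .
\]
\end{lemma}

\begin{proof}
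Let $0\le s_0<2h$ and $s_j=s_0+2jh\in[0,2]$. Let $x_j$ be the restriction of $\nabla u_{s_j}$ to
$\{s_j<z<s_{j+1}\}$. For any complex elliptic coefficient $B$ in place of $A$, the energy
estimate gives $\|x_j\|_{L^2}\le C$.

If $B$ is Hermitian, then $\sum_j\|x_j\|_{L^2}^2\le C$. In case (D) this holds because the
$u_{s_j}$, extended by zero, are the orthogonal projections of one function onto a decreasing
family of subspaces. The differences $u_{s_j}-u_{s_{j+1}}$ are thus mutually orthogonal, and the
$j$th difference equals $u_{s_j}$ on the $j$th strip. In case (N), $u_s$ minimizes
\[
\int_{\cC_s}|B^{1/2}\nabla u-B^{-1/2}G|^2+\sum_{Q\text{ upper}}|u_Q-c_Q|^2 .
\]
The minimum $J(s)$ lies in $[0,C]$. Restricting $u_{s_j}$ to $\cC_{s_{j+1}}$ shows that
\[
J(s_j)-J(s_{j+1})\ge\int_{s_j<z<s_{j+1}}|B^{1/2}x_j-B^{-1/2}G|^2,
\]
and we sum over $j$.

For a set $I$ of indices, apply Lemma \ref{interp} with $\vt_0=0$ to $F=(x_j)_{j\in I}$. For the
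coefficient $A$ this gives $\sum_{j\in I}\|x_j\|_{L^2}^2\le C|I|^{1-\tau}$ for any
$\tau<1-2\vt/\pi$. So the $k$th largest of the numbers $\|x_j\|_{L^2}$ is at most
$Ck^{-\tau/2}$. Taking $\tau>2/q$, we get $\sum_j\|x_j\|_{L^2}^q\le C$. It remains to integrate
in $s_0$.
\end{proof}

An \emph{edge} $e$ is a pair of adjacent upper cells $Q,Q'$, and we write
$\partial_ev=v_Q-v_{Q'}$. In case (D) each cell $Q=S\times(3,4)$ also counts as an edge, with
$\partial_ev=v_Q$. For a cell or an edge, let $d_S(\cdot)$ be $1$ plus its distance to
$S\times\{0\}$. Define
\[
[v]^2=\sum_e|\partial_ev|^2,\qquad[v]_S^2=\sum_e\frac{|\partial_ev|^2}{d_S(e)^{d}},\qquad
G_S^2=\sum_Q\frac{\|G\|^2_{L^2(Q)}}{d_S(Q)^{d}} .
\]
Then $\sum_S[v]_S^2\le C[v]^2$ and $\sum_SG_S^2\le C\|G\|_{L^2}^2$. Also
$[v]\le C\|\nabla v\|_{L^2(\cC_s)}$ for $v\in\cV_s$ and $0\le s\le2$. Hence, given
$\ell=(\ell_e)$ with $\sum|\ell_e|^2\le1$, there is $v_s\in\cV_s$ such that
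\begin{equation}\label{vs}
\int_{\cC_s}A\nabla u\cdot\nabla v_s=\ell(u):=\sum_e\ell_e\cdot\partial_eu
\quad\text{for all }u\in\cV_s .
\end{equation}

Fix $q$ as in Lemma \ref{strip}, with $q<4$ under (H1). We use the local $W^{1,p}$ estimate for
solutions of the homogeneous system with a homogeneous Dirichlet or Neumann condition on a flat
boundary. Under (H1) it holds for some $p>2$, by Meyers' theorem. Under (H2) we choose $\e_0$ so
small that it holds for $p=2q$, by freezing the coefficients.

\begin{lemma}\label{local}
Let $S_s=S\times(s,s+2h)$. There are nonnegative functions $m_S,m_S^*$ on $[0,2]$, independent of
$\ell$, such that
\begin{align}
\|\nabla w_s\|_{L^2(S_s)}+\|G\|_{L^2(S_s)}&\le m_S(s)\,(G_S+[w_s]_S),\label{loc1}\\
\|\nabla v_s\|_{L^2(S_s)}&\le m_S^*(s)\,\beta_S,\label{loc2}
\end{align}
where the numbers $\beta_S=\beta_S(s,\ell)$ satisfy $\sum_S\beta_S^2\le C$. Moreover,
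\begin{equation}\label{loc3}
\|m_S\|_{L^{\tilde q}}+\|m^*_S\|_{L^{\tilde q}}\le C_{\tilde q}\,h^{1/\tilde q}
\ \text{ for }q\le \tilde q<\infty,
\qquad\|m_S^*\|_{L^\infty}\le Ch^{1/2-1/p}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be the distance to $S\times\{0\}$. For $0<\gamma\le1$,
\[
|\mathcal B_s(e^{\gamma\psi}u,e^{-\gamma\psi}v)-\mathcal B_s(u,v)|\le C\gamma\|u\|_{H^1}\|v\|_{H^1}.
\]
Thus, for a small fixed $\gamma$, problem \eqref{mass} is uniquely solvable in the class
$e^{-\gamma\psi}u\in H^1$, with the corresponding weighted estimate.

Call a solution of \eqref{mass} \emph{elementary at $Q$} if its only datum is either
$G1_Q/\|G\|_{L^2(Q)}$, or a coordinate vector $c_Q$ at the upper cell $Q$. These data do not depend
on $s$. For such a solution the weighted estimate gives
$\|\nabla u_s\|_{L^2(S\times(s,3))}\le Ce^{-\gamma d_S(Q)}$. Combining this with Lemma \ref{strip}
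for an exponent slightly smaller than $q$, we obtain
\begin{equation}\label{elem}
\int_0^2\|\nabla u_s\|_{L^2(S_s)}^{\tilde q}\,ds\le Che^{-c\,d_S(Q)}\qquad(\tilde q\ge q).
\end{equation}
An elementary solution of the second kind solves the homogeneous problem in $\{s<z<3\}$. For it,
the $W^{1,p}$ estimate and H\"older's inequality also give
\begin{equation}\label{elem2}
\|\nabla u_s\|_{L^2(S_s)}\le Ch^{1/2-1/p}e^{-\gamma d_S(Q)} .
\end{equation}

Now $w_s$ solves \eqref{mass} in the weighted class, with $c_Q=(w_s)_Q$. In case (N) we normalize
$w_s$ to have mean zero on $S\times(3,4)$. In both cases, summing along a path of edges gives
$|c_Q|\le Cd_S(Q)^d[w_s]_S$. Also $\|G\|_{L^2(Q)}\le d_S(Q)^dG_S$. Expanding $w_s$ in elementary
solutions, we obtain \eqref{loc1} with
\[
m_S(s)=\frac{\|G\|_{L^2(S_s)}}{G_S}
+C\sum_Qd_S(Q)^d\sum_{u\text{ elementary at }Q}\|\nabla u_s\|_{L^2(S_s)} .
\]
The first term is bounded, and the integral of its square is at most $Ch$. The second is controlled
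by \eqref{elem}.

Similarly, $v_s$ solves \eqref{mass} for $A^*$, with $G=0$ and
$c_Q=(v_s)_Q+\sum_{e\ni Q}\pm\ell_e$. This gives \eqref{loc2} with
$\beta_S^2=[v_s]_S^2+\sum_ed_S(e)^{-d}|\ell_e|^2$. The function $m_S^*$ involves only elementary
solutions of the second kind, so \eqref{elem} and \eqref{elem2} both apply to it.
\end{proof}

\begin{lemma}\label{shift}
There is $a\in(1/2,1)$ such that, for all $L\ge6$,
\begin{multline*}
\int_0^1\|\nabla(w_{s+h}-w_s)\|^2_{L^2(z>L)}\,ds\\
\le Ch^{2a}\|G\|_{L^2}^2+\frac{C}{L^2}\int_0^1\|\nabla(w_{s+h}-w_s)\|^2_{L^2(z>3)}\,ds .
\end{multline*}
\end{lemma}

\begin{proof}
{\bf Step 1: Duality.} Let $0\le s\le2-h$. In case (D), extend $w_{s+h}$ by zero. Let $\rho(z)$
equal $1$ for $z\le s+h$, vanish for $z\ge s+2h$, and be linear in between. Since
$(1-\rho)v_s\in\cV_{s+h}$, equations \eqref{ws} and \eqref{vs} give
\[
\ell(w_s-w_{s+h})=\int_{\cC_s}(G-A\nabla w_{s+h})\cdot\nabla(\rho v_s).
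\]
Here $\|\nabla(\rho v_s)\|_{L^2(S_s)}\le C\|\nabla v_s\|_{L^2(S_s)}$, because $v_s=0$ on $\{z=s\}$.
In case (N), let $\tilde v$ be the even extension of $v_{s+h}$ across $\{z=s+h\}$. Then
\[
\ell(w_s-w_{s+h})=\int_{\cC_{s+h}}(A\nabla w_s-G)\cdot\nabla\tilde v
=-\int_{s<z<s+h}(A\nabla w_s-G)\cdot\nabla\tilde v .
\]
In either case we split the integral according to the boxes $S$, apply Lemma \ref{local} and the
Cauchy--Schwarz inequality, and take the supremum over $\ell$. For a.e.\ $s$ this yields
\[
[w_{s+h}-w_s]^2\le C\sum_S\omega_S(s)^2(G_S+M_S)^2,
\]
where $M_S=\operatorname{ess\,sup}_{0<s<2}[w_s]_S$ and
\[
\omega_S(s)=\big(m_S(s)+m_S(s+h)\big)\big(m^*_S(s)+m^*_S(s+h)\big).
\]

By \eqref{loc3}, $\|\omega_S\|_{L^2}\le Ch^a$ for some $a\in(1/2,1)$. Under (H1) we bound both
factors in $L^4$, interpolating between $L^q$ and $L^\infty$ for the second, and obtain
$a=\frac12+(\frac12-\frac1p)(1-\frac q4)$. This is where $\vt<\pi/4$ is used. Under (H2) we bound
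them in $L^q$ and $L^\infty$, and obtain $a=\frac12+\frac1{2q}$. With
$\mathcal M^2=\sum_SM_S^2$ we conclude that
\begin{equation}\label{boot}
\int_0^{2-h}[w_{s+h}-w_s]^2\,ds\le Ch^{2a}\big(\|G\|_{L^2}^2+\mathcal M^2\big).
\end{equation}

{\bf Step 2: Estimate for $\mathcal M$.} There are finitely many boxes, so $\mathcal M<\infty$. Let
$1/2<a'<a$ and $0<h_0\le1/4$. The embedding $H^{a'}(0,2)\subset L^\infty$ for Hilbert-valued
functions gives
\[
M_S^2\le C_{h_0}\int_0^2[w_s]_S^2\,ds
+C\int_0^{h_0}\!\!\int_0^{2-h}[w_{s+h}-w_s]_S^2\,ds\,\frac{dh}{h^{1+2a'}} .
\]
Summing over $S$ and using \eqref{boot}, we get
$\mathcal M^2\le C_{h_0}\|G\|_{L^2}^2+Ch_0^{2(a-a')}\mathcal M^2$. For small $h_0$ this implies
\begin{equation}\label{max}
\mathcal M\le C\|G\|_{L^2}.
\end{equation}

{\bf Step 3: From means to gradients.} The function $u=w_{s+h}-w_s$ solves the homogeneous system
in $\{z>2\}$. Interpolating its means by a Lipschitz partition of unity, we obtain $\tilde u$ with
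\[
\|\nabla\tilde u\|_{L^2(z>3)}\le C[u],\qquad\|u-\tilde u\|_{L^2(z>3)}\le C\|\nabla u\|_{L^2(z>3)} .
\]
Test the system with $\rho^2(u-\tilde u)$, where $\rho(z)$ now increases linearly from $0$ at $z=3$
to $1$ at $z=L$. The result is
$\|\nabla u\|_{L^2(z>L)}\le C[u]+CL^{-1}\|\nabla u\|_{L^2(z>3)}$. Together with \eqref{boot} and
\eqref{max}, this proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{near}]
By Lemma \ref{limit} we may assume that $n$ is rational. Let $z=-x\cdot n$. Let
$\cC=\Sigma\times\R$ be the quotient of $\R^d$ by $d-1$ long, mutually orthogonal vectors of
$\Z^d\cap n^\perp$. Choose $s_*\in[1,2]$ of the form $k\cdot n$ with $k\in\Z^d$. Since
$\Sigma\times(t,t+s_*)$ is a fundamental domain of a sublattice of $\Z^d$,
\begin{equation}\label{slice}
\int_{\T^d\times\R}F=\frac1{s_*|\Sigma|}\int_0^{s_*}\!\!\int_\cC F(x,z-s)\,dx\,ds
\qquad\text{for }F\ge0 .
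\end{equation}
The inner integral is $s_*$-periodic in $s$.

The covering map $(x,s)\mapsto(x,z-s)$ turns $D$ into $\nabla_x$. So for a.e.\ $s$ the slice
$Y(x,z-s)$ is the gradient of the finite-energy solution in $\cC_s$ with datum $\phi$. Let
$\eta_0(z)\in C_c^\infty(\R)$ equal $1$ on $[0,5]$. For a.e.\ $s\in[0,4]$ the slice equals
\[
\begin{aligned}
&\text{(D)}&&\nabla w_s+\nabla(\eta_0\phi),&&\text{with }G=-A\nabla(\eta_0\phi),\\
&\text{(N)}&&\nabla w_s,&&\text{with }G_i=\partial_j(\eta_0\phi_{ij}-\eta_0\phi_{ji}).
\end{aligned}
\]
In both cases $\|G\|_{L^2}^2\le C|\Sigma|$. By \eqref{loc1}, \eqref{loc3} and \eqref{max},
\[
\int_0^2\|\nabla w_s\|^2_{L^2(s<z<s+2h)}\,ds\le Ch^{2/q}|\Sigma| .
\]
With \eqref{slice} this gives the first estimate in \eqref{near-est}, for $\delta=1/q$.

Next let $\Psi(r)=\|\Delta_hY\|_{L^2(t>r)}$. By \eqref{slice},
\[
\Psi(r)^2=\frac1{s_*|\Sigma|}\int_0^{s_*}\|\nabla(w_{s+h}-w_s)\|^2_{L^2(z>s+h+r)}\,ds .
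\]
Let $4h\le r\le1$, and let $i$ be an integer with $0\le ir\le s_*$. We apply Lemma \ref{shift}
after translating by $ir$ and dilating by $1/r$. These operations preserve its hypotheses. We obtain
\begin{multline*}
\int_{ir}^{(i+1)r}\|\nabla(w_{s+h}-w_s)\|^2_{L^2(z>s+h+Lr)}\,ds\\
\le Cr\Big(\frac hr\Big)^{2a}\|G\|_{L^2}^2
+\frac C{L^2}\int_{ir}^{(i+1)r}\|\nabla(w_{s+h}-w_s)\|^2_{L^2(z>s+h+r)}\,ds .
\end{multline*}
Summing over $i$ gives $\Psi(Lr)\le C(h/r)^a+CL^{-1}\Psi(r)$. Since $a<1$, we can fix $L$ with
$CL^{a-1}\le1/2$. Iterating from $r=4h$, and using that $\Psi$ is bounded and nonincreasing, we
obtain $\Psi(r)\le C(h/r)^a$.
\end{proof}

\section{Estimates far from the boundary}

In this section and the next, $\|\cdot\|$ denotes the norm of $L^2(\T^d)$ or the associated
operator norm, and $\|F\|_1=\int_\R\|F(\cdot,t)\|\,dt$.

\begin{theorem}\label{far}
Assume {\rm(H1)} or {\rm(H2)}. Let $A$ and $\phi$ be smooth, let $\|\phi\|_{H^1}\le1$, and let $n$
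be Diophantine. Then
\[
\|Y\|_1\le C\quad\text{and}\quad\|\Delta_hY\|_1\le C|h|^b\quad\text{for all }h\in\R,
\]
where $b>1/2$ and $C$ depend only on $d,m,\lambda$, and on $\vt$ or $r_0$.
\end{theorem}

\begin{proof}
{\bf Step 1: Set-up and reduction.} It suffices to consider $0<h\le1$. For $h\le r\le1$ and
$b_0\in(1/2,a)$, Theorem \ref{near} gives
\[
\int_r^{2r}\|\Delta_hY\|\,dt\le Cr^{1/2}\min\{r^\delta,(h/r)^a\}
\le Ch^{b_0}r^{1/2+\delta(1-b_0/a)-b_0}.
\]
Choose $b_0$ so close to $1/2$ that the last exponent is positive. Sum over dyadic $r$. The range
$|t|\le2h$ contributes at most $Ch^{1/2+\delta}$, and the range $1\le t\le5$ at most $Ch^a$. Hence
\begin{equation}\label{nearL1}
\int_{-\infty}^5\|\Delta_hY\|\,dt\le Ch^{b_0}.
\end{equation}

Define
\[
\begin{aligned}
&\text{(D)}&&J=1_X\big(Y-D(\eta\phi)\big),&&\mathsf A=A,&&K=AY,\\
&\text{(N)}&&J=1_X\big(AY-\cR(\eta\phi)\big),&&\mathsf A=A^{-1},&&K=Y.
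\end{aligned}
\]
Let $\pi(\xi)$ be the orthogonal projection of $\R^d$ onto $\R\xi$ in case (D), and onto $\xi^\perp$
in case (N). With respect to $D$, the field $J$ is curl free on $\T^d\times\R$ in case (D), and
divergence free there in case (N). The same is true of
\[
Z(\theta,t)=\int_0^\infty J(\theta+\tau n,t-\tau)\,d\tau,
\]
which satisfies $(n\cdot D)Z=-J$. Let $\rho(t)$ be smooth, with $\rho=0$ for $t\le1$ and $\rho=1$
for $t\ge2$. Put
\[
U=\rho J+\rho'\pi(n)Z,\qquad F_0=\rho'\mathsf A\pi(n)Z,\qquad F_1=\rho'K .
\]
Then $\mathsf AU=\rho K+F_0$. In case (D), $U=-D(\rho\,n\cdot Z)$ is curl free. In case (N),
$U=-\cR\Phi$ with $\Phi_{ij}=\rho Z_in_j$, so $U$ is divergence free. By Lemma \ref{smooth}, $U$ is
smooth and rapidly decreasing.

By \eqref{nearL1}, $\|Z(\cdot,t)\|\le C$ and $\|\Delta_hZ(\cdot,t)\|\le Ch^{b_0}$ for $t\le4$. So it
suffices to prove the theorem with $U$ in place of $Y$. Moreover, if $1/2<b_1<b_0$, these bounds and
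\eqref{near-est} show that $U$ and $F=(F_0,F_1)$ are bounded in $H^{b_1}(\R;L^2(\T^d))$.

Let $\widehat U(\zeta)=\int Ue^{-i\zeta t}dt$. For $j\in\Z$ put
\[
\beta_j^2=\int_\R\Big(\|\widehat U\|^2+\sum_{l\le3}\|\partial_\zeta^l\widehat F\|^2\Big)
\frac{d\zeta}{(1+|\zeta-j|)^4}.
\]
Since $F$ is supported in $1\le t\le2$, we have
\begin{equation}\label{betaj}
\sum_j(1+|j|)^{2b_1}\beta_j^2\le C,\qquad
\|\widehat F\|_{C^2([j-3,j+3];L^2)}\le C\beta_j .
\end{equation}

{\bf Step 2: The equation in Fourier variables.} A subscript $k\in\Z^d$ denotes a Fourier
coefficient in $\theta$. The symbol of $D$ is $i\xi_k$, where $\xi_k=2\pi k-\zeta n$. Let
$\Pi(\zeta)$ be the orthogonal projection on $L^2(\T^d)$ that acts as $\pi(\xi_k)$ on the $k$th
mode; on the mode $k=0$ it is $\pi(n)$. Then $\Pi\widehat U=\widehat U$. For $k\ne0$ write
\[
\xi_k=\kappa_ke+sn,\qquad\kappa_k=2\pi|k-(k\cdot n)n|>0,\qquad s=\zeta_k-\zeta,\qquad
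\zeta_k=2\pi k\cdot n,
\]
where $e\perp n$ is a unit vector. Let $(e',e'')=(e,n)$ in case (D), and $(e',e'')=(n,-e)$ in case
(N). Put $\tilde\xi_k=\kappa_ke'+se''$. In both cases
\begin{equation}\label{proj}
\pi(\xi_k)e'=\kappa_k\tilde\xi_k/|\xi_k|^2,\qquad\pi(\xi_k)e''=s\,\tilde\xi_k/|\xi_k|^2 .
\end{equation}

For $t>0$ the field $K$ is divergence free in case (D). In case (N) it is of the form $DV$, and $K_k$
lies in the plane spanned by $e$ and $n$. In both cases it follows that $\pi(n)K_0=0$ and
\[
\tilde\xi_k\cdot\widehat{(\rho K)}_k=c_k(\zeta):=ie''\cdot\widehat F_{1,k}(\zeta).
\]
Therefore
\begin{equation}\label{four}
\Pi\mathsf A\widehat U=\Pi\widehat F_0
+\sum_{k\ne0}\frac{\tilde\xi_k\otimes c_k}{|\xi_k|^2}\,e^{2\pi ik\cdot\theta}.
\end{equation}

Call $k\ne0$ \emph{resonant for $j$} if $|\xi_k(\zeta)|<1$ for some $\zeta\in[j-1,j+1]$. In that
case $\kappa_k<1$, $|\zeta_k-j|\le2$, and $|\xi_l|\ge2\pi-5>1$ on $[j-3,j+3]$ for all $l\ne k$. In
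particular, each $j$ has at most one resonant $k$. For this $k$ write $\kappa=\kappa_k$ and
$c_k(\zeta)=c+s\,c^1(\zeta)$, where $c=c_k(\zeta_k)$. By \eqref{betaj} and \eqref{proj}, equation
\eqref{four} on $[j-3,j+3]$ takes the form
\begin{equation}\label{res}
\Pi\mathsf A\widehat U=\Pi f+\frac{\tilde\xi_k\otimes c}{|\xi_k|^2}\,e^{2\pi ik\cdot\theta}
=\Pi\Big(f+\frac{e'\otimes c}{\kappa}\,e^{2\pi ik\cdot\theta}\Big),
\end{equation}
where $\|f\|+\|\partial_\zeta f\|+|c|\le C\beta_j$.

{\bf Step 3: Cancellation of the small divisor.} We claim that
\begin{equation}\label{cancel}
|c|\le C\kappa\beta_j .
\end{equation}
The reason is that $U$ vanishes for $t<1$. Let $R=M\kappa$, where $M\ge1$ is a large constant to be
chosen. We may assume $R\le1$, since otherwise \eqref{cancel} follows from $|c|\le C\beta_j$.

Put $w=\kappa^{-1}e'\cdot U_k$. By \eqref{proj},
$\widehat w=\tilde\xi_k\cdot\widehat U_k/|\xi_k|^2$, and so $|s\widehat w|\le\|\widehat U\|$. Pairing
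\eqref{res} with $\widehat U$ and using ellipticity, we obtain
\begin{equation}\label{point}
\|\widehat U\|^2\le C\beta_j^2+C_1\operatorname{Re}(\bar c\cdot\widehat w)\qquad\text{for }|s|\le1,
\end{equation}
with a fixed constant $C_1$. Let
\[
\omega(\zeta)=(1-is/R)^{-2},\qquad I^2=\int_\R|\omega|^2\|\widehat U\|^2d\zeta .
\]
For $|s|>1$ we have $|\omega|^2\le R^4s^{-4}$. So the integral of
$|\omega|^2(\|\widehat U\|^2+|c||\widehat w|)$ over $|s|>1$ is at most $CR^4\beta_j^2$. Integrating
\eqref{point} against $|\omega|^2$, we therefore get
\[
I^2\le CR\beta_j^2+C|c|\,\Big|\int_\R|\omega|^2\widehat w\,d\zeta\Big| .
\]

Now $\omega$ is the Fourier transform of $R^2te^{-Rt+i\zeta_kt}1_{t>0}$. The convolution of this
function with $w$ vanishes at $t=0$. Hence $\int\omega\widehat w\,d\zeta=0$, and
\[
\Big|\int|\omega|^2\widehat w\,d\zeta\Big|
=\Big|\int\frac{\bar\omega-1}{s}\,\omega\,s\widehat w\,d\zeta\Big|\le CR^{-1/2}I .
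\]
It follows that $I^2\le CR\beta_j^2+C|c|^2/R$. On the other hand, for $|s|\le\kappa$ we have
$|\omega|\ge1/2$, and \eqref{res} gives $|c|/\kappa\le C(\|\widehat U\|+\beta_j)$. Squaring and
integrating over $|s|\le\kappa$,
\[
\frac{|c|^2}\kappa\le CI^2+C\kappa\beta_j^2\le CM\kappa\beta_j^2+\frac{C|c|^2}{M\kappa},
\]
with $C$ independent of $M$. Taking $M$ large proves \eqref{cancel}.

{\bf Step 4: One frequency window.} Choose $\varphi\in C_c^\infty(-1,1)$ such that the translates
$\varphi_j=\varphi(\cdot-j)$ sum to $1$. By \eqref{res} and \eqref{cancel}, or directly by
\eqref{four} if there is no resonance, on $[j-1,j+1]$ we have
\[
\widehat U=\Gamma(\Pi)\tilde f,\qquad\|\tilde f\|+\|\partial_\zeta\tilde f\|\le C\beta_j,\qquad
\Gamma(\Pi)=(\Pi\mathsf A\Pi+I-\Pi)^{-1}\Pi .
\]
By ellipticity, $\Gamma$ is bounded and Lipschitz in operator norm on the set of orthogonal
projections. Let $\Pi^0$ be obtained from $\Pi$ by replacing $\pi(\xi_k)$ with $\pi(n)$ on the
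resonant mode, if there is one. Then
\[
\|\partial_\zeta\Pi^0\|\le C,\qquad\|\Pi-\Pi^0\|\le\frac{C\kappa}{\kappa+|s|},\qquad
\|\partial_\zeta\Pi\|\le C+\frac{C\kappa}{\kappa^2+s^2}.
\]
Split $\varphi_j\widehat U$ into $\varphi_j\Gamma(\Pi^0)\tilde f$ and
$\varphi_j(\Gamma(\Pi)-\Gamma(\Pi^0))\tilde f$. Each of these two pieces $\widehat g$ satisfies
\begin{equation}\label{piece}
\int_\R\big(\varrho^{-1}\|\widehat g\|^2+\varrho\|\partial_\zeta\widehat g\|^2\big)\,d\zeta
\le C\beta_j^2,
\end{equation}
with $\varrho=1$ for the first and $\varrho=\kappa$ for the second. For any $g$, the left side of
\eqref{piece} dominates $\|g\|_1^2$ up to an absolute constant. This follows from Plancherel's theorem
and the Cauchy--Schwarz inequality with the weight $\varrho/(1+\varrho^2t^2)$.

{\bf Step 5: Summation.} For $N=1,2,4,\dots$ let $\widehat U^N$ be the sum of $\varphi_j\widehat U$
over $N\le1+|j|<2N$. The resonant vectors that occur satisfy $|k|\le CN$. If two of them, $k$ and $l$,
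are linearly independent, then
\[
1\le|k\wedge l|\le CN(\kappa_k+\kappa_l).
\]
So those with $\kappa_k<1/(2CN)$ are integer multiples of one vector $k_0$, and satisfy
$\kappa_{k_0}\le\kappa_k\le CN\kappa_{k_0}$. The numbers $\varrho$ thus lie in at most $C\log(2N)$
dyadic intervals.

Group the pieces according to these intervals. Their supports have bounded overlap. So the sum of each
group satisfies \eqref{piece} with right side $C\sum\beta_j^2\le CN^{-2b_1}$. Hence
\[
\|U^N\|_1\le CN^{-b_1}\log(2N).
\]
By Bernstein's inequality, $\|\Delta_hU^N\|_1\le C\min\{1,hN\}\|U^N\|_1$. Summing over $N$ proves the
theorem for any $b\in(1/2,b_1)$.
\end{proof}

\section{Regularity for Dirichlet and Neumann problems}

In \eqref{mu} and \eqref{nu}, everything except $E_n$ depends smoothly on $n$, and $\chi_p$,
$\sigma_p$ are bounded in $H^1(\T^d)$ by $C|p|$. So the main step is the following estimate.

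\begin{theorem}\label{Elip}
Under the hypotheses of Theorem \ref{main}, or under {\rm(H2)} with $\beta=1$,
\begin{equation}\label{Eest}
|E_n(\phi,\psi)-E_{\tilde n}(\phi,\psi)|\le C|n-\tilde n|^\beta\|\phi\|_{H^1}\|\psi\|_{H^1}
\quad\text{for all }n,\tilde n\in\bS^{d-1}.
\end{equation}
\end{theorem}

\begin{proof}
{\bf Step 1: The Lipschitz case.} Assume (H1) or (H2), and let
$\|\phi\|_{H^1}=\|\psi\|_{H^1}=1$. Mollification preserves \eqref{ell}, (H1) and (H2). By Lemma
\ref{limit} we may therefore assume that $A,\phi,\psi$ are smooth and that $n,\tilde n$ are
Diophantine. Write $D=D_n$, $v=n-\tilde n$ and $\widetilde D=D_{\tilde n}=D+v\,\partial_t$. Let $Y=DV$
be the field for $(A,n,\phi)$, and let $Y^*=\widetilde DW$ be the field for $(A^*,\tilde n,\psi)$. Here
$V$ and $W$ are the decaying potentials of Lemma \ref{smooth}. Then
\[
V(\theta,t)=\int_0^\infty n\cdot Y(\theta-\tau n,t+\tau)\,d\tau,
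\]
and we use this formula to define $V$ for $t<0$ as well. We do the same for $W$. By Theorem \ref{far},
for all $t$ and $h$,
\begin{equation}\label{VW}
\|V(\cdot,t)\|+\|W(\cdot,t)\|\le C,\qquad
\|\Delta_hV(\cdot,t)\|+\|\Delta_hW(\cdot,t)\|\le C|h|^b .
\end{equation}

Consider
\begin{align*}
\mathcal D&=\int_XA\widetilde DV\cdot\widetilde DW-\int_XADV\cdot DW\\
&=\int_{\T^d\times\R}\big\{(v\cdot A^*Y^*)\cdot\partial_tV+(v\cdot AY)\cdot\partial_tW\big\}.
\end{align*}
Take an inhomogeneous Littlewood--Paley decomposition in $t$. It commutes with multiplication by
$A(\theta)$. By Theorem \ref{far}, the pieces of $Y$ and $Y^*$ at frequency $N$ are $O(N^{-b})$ in
$L^1(\R;L^2)$. By \eqref{VW}, those of $\partial_tV$ and $\partial_tW$ are $O(N^{1-b})$ in
$L^\infty(\R;L^2)$. Thus
\[
|\mathcal D|\le C|v|\sum_{N\text{ dyadic}}N^{1-2b}\le C|v| .
\]

In case (D), Lemma \ref{curl} gives $D(W-\eta\psi)\in\cH_n^0$ and
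$\widetilde D(V-\eta\phi)\in\cH_{\tilde n}^0$. Hence
$\mathcal D=E_{\tilde n}(\phi,\psi)-E_n(\phi,\psi)$. In case (N), by \eqref{ibp} and \eqref{Y},
\begin{align*}
\int_XADV\cdot DW&=\int_{\T^d}(T_{ij}\cdot\nabla\phi_{ij})\cdot W(\cdot,0),\\
E_{\tilde n}(\phi,\psi)&=\int_{\T^d}(\widetilde T_{ij}\cdot\nabla\phi_{ij})\cdot W(\cdot,0),
\end{align*}
where $\widetilde T_{ij}$ corresponds to $\tilde n$. By \eqref{VW} these differ by $O(|v|)$. In the
same way, $\int_XA\widetilde DV\cdot\widetilde DW=E_n(\phi,\psi)+O(|v|)$. This proves \eqref{Eest} with
$\beta=1$.

{\bf Step 2: Larger angles.} Formulas \eqref{Y} and \eqref{E} define a bilinear form $E_n^B$ for complex
elliptic $B$, and it is holomorphic in $B$. A complex system of $m$ equations is a real system of $2m$
equations, with the same ellipticity constant and the same sector angle. So Step 1 applies to $E_n^B$.

Let $\vt\ge\pi/4$. Since $\beta<2-4\vt/\pi=(\pi/2-\vt)/(\pi/4)$, there is $\vt_0<\pi/4$ with
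$\beta<(\pi/2-\vt)/(\pi/2-\vt_0)$. Apply Lemma \ref{interp} to
$F(B)=E_n^B(\phi,\psi)-E_{\tilde n}^B(\phi,\psi)$, with $\tau=\beta$, $M_0=C|n-\tilde n|$ and $M_1=2C$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By \eqref{mu}, \eqref{nu} and Theorem \ref{Elip}, the linear maps $\phi\mapsto\mu(\cdot,\phi)$ and
$\phi\mapsto\nu(\cdot,\phi)$ are bounded from $H^1(\T^d)$ to $C^{0,\beta}(\bS^{d-1})$. Now use
\eqref{bar} and the fact that $n(x)$ is Lipschitz on $\partial\Omega$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{cont}]
A continuous $A$ satisfies (H2), so the first assertion follows as above. Suppose now that $A$ is
Lipschitz. For complex $B$, define $\mu^B$ and $\nu^B$ by \eqref{mu} and \eqref{nu}, taking transposes
without conjugation. Let $\Lambda_B(\phi)$ denote either $\mu^B(n,\phi)$, or
$(\mu^B(n,\phi)-\mu^B(\tilde n,\phi))/|n-\tilde n|$, or one of the analogous expressions for $\nu^B$.

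If $\|B-A\|_\infty$ is small, the real form of $B$ satisfies (H2), and so
$|\Lambda_B(\phi)|\le C\|\phi\|_{H^1}$. Since $\Lambda_B$ is holomorphic in $B$, Cauchy's estimate gives
\[
|\Lambda_B(\phi)-\Lambda_A(\phi)|\le C\|B-A\|_\infty\|\phi\|_{H^1}.
\]
For $B=A(\cdot+y)$ we have $\Lambda_B(\phi)=\Lambda_A(\phi(\cdot-y))$. Dividing by $|y|$ and letting
$y\to0$, we find $|\Lambda_A(\partial_i\phi)|\le C\|\phi\|_{H^1}$ for smooth $\phi$. Every smooth $\phi$
is the sum of its mean and $\partial_i\psi_i$, where $\|\psi_i\|_{H^1}\le C\|\phi\|_{L^2}$. Hence
$|\Lambda_A(\phi)|\le C\|\phi\|_{L^2}$.
\end{proof}

\section{Sharpness of the exponent}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
We first treat case (D) with $d=2$. Choose $\vt_1\in(0,\vt)$ and $\omega\in(\pi/2,\pi)$ such that
\[
\alpha=(\pi/2-\vt_1)/\omega\quad\text{satisfies}\quad4\alpha<\beta .
\]

{\bf Step 1: A scalar corner singularity.} Let
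\[
\mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
L=\begin{pmatrix}1&\cos\omega\\0&\sin\omega\end{pmatrix},\qquad
a_+=L^{-1}(I-\tan\vt_1\,\mathsf J)L^{-T}.
\]
Let $a_-$ be $a_+$ with the signs of its off-diagonal entries reversed. Define a $1$-periodic matrix
function of $x\in\R$ by
\[
a(x)=a_\pm\ \text{ for }0<\pm x<\tfrac14,\qquad a(x+\tfrac12)=a(x)^T .
\]
Its sector angle is $\vt_1$. We work on $\T\times(0,\infty)$ with coordinates $(x,t)$. Put
$S_1=\{|x|<1/8\}$ and $S_2=\{|x-1/2|<1/8\}$.

Let $\dv(a\nabla u)=0$ in $S_1$, with $u=0$ at $t=0$. The map $\zeta=|x|+e^{i\omega}t$ takes each
quadrant at the origin to the sector $0<\varphi=\arg\zeta<\omega$, and $u$ is harmonic in $\zeta$. The
part of $u$ that is odd in $x$ vanishes on both sides of the sector. It therefore has an expansion with
exponents $j\pi/\omega$, $j\ge1$.

The even part $u_{\rm ev}$ vanishes at $\varphi=0$. At $\varphi=\omega$ it satisfies
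$\partial_\varphi u_{\rm ev}=\tan\vt_1\,r\partial_ru_{\rm ev}$. Writing
$u_{\rm ev}=\operatorname{Im}H$ with $H$ holomorphic, these conditions say that $\zeta^{1-\alpha}H'$ is
real on both sides. By Schwarz reflection and the local finiteness of the energy,
$u_{\rm ev}=\sum_{j\ge0}\ell_j\operatorname{Im}\zeta^{\alpha+j\pi/\omega}$. Put
$\Psi=\operatorname{Im}\zeta^\alpha$ and $\ell(u)=\ell_0$. Since $\pi/\omega>1$, near the origin we have
\[
|\ell(u)|+|\nabla u-\ell(u)\nabla\Psi|\le C\|\nabla u\|_{L^2(S_1\cap\{t<1\})}.
\]
If $u>0$, then $\ell(u)>0$, because every term with $j\ge1$ changes sign.

Fix $\delta>0$ so small that
\[
K:=\int_{|x|<\delta,\ t>0}e^{2\pi it}|\nabla\Psi|^2
=\delta^{2\alpha}\int_{|x|<1,\ t>0}e^{2\pi i\delta t}|\nabla\Psi|^2\ne0 .
\]
The integrals converge absolutely, since $0<\alpha<1/2$. For a large integer $N$ let
\[
c_1=1_{\{|x|<\delta/N\}}e^{2\pi iNt},\qquad c_2=1_{\{|x-1/2|<\delta/N\}}e^{-2\pi iNt}.
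\]
We use the standard exponential energy estimate on a half-cylinder. If $u$ has finite energy, vanishes at
$t=0$, and solves $\dv(a\nabla u-F)=0$, or the same equation with $a^T$, then
\begin{equation}\label{expw}
\|e^{\gamma t}\nabla u\|_{L^2}\le C\|e^{\gamma t}F\|_{L^2}
\end{equation}
for a small fixed $\gamma>0$. By duality it also holds with $-\gamma$.

Away from the origin, gradients of solutions in $S_1$ are locally bounded, since the interface is flat.
Also $\|\nabla\Psi\|_{L^2(|x|<\delta/N)}=CN^{-\alpha}$. So any two solutions $u,w$ in $S_1$ that vanish at
$t=0$ satisfy
\begin{multline}\label{asym}
\Big|\int c_1\nabla u\cdot\nabla w-KN^{-2\alpha}\ell(u)\ell(w)\Big|\\
\le CN^{-\alpha-1/2}\|e^{\gamma t}\nabla u\|_{L^2(S_1)}\|e^{-\gamma t}\nabla w\|_{L^2(S_1)} .
\end{multline}
The same estimate holds in $S_2$, with $a^T$, $c_2$, $\overline K$, and the corresponding functional
$\ell'$ at $(1/2,0)$.

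{\bf Step 2: A triangular system.} For $b_1,b_2\in L^\infty(\T^2)$ define $A$ by
\[
A\nabla u=\big(a\nabla u_1,\ \ a^T\nabla u_2+b_1\nabla u_1,\ \ a\nabla u_3+b_2\nabla u_2\big),
\qquad a=a(\theta_1).
\]
If $b_1,b_2$ are real and small, then $A$ is elliptic and $\vt(A)<\vt$. Take
$\phi=(\phi_1(\theta_1),0,0)$, where $\phi_1\ge0$ is smooth, vanishes for $|\theta_1|<1/4$, and is not
identically zero. The three equations are solved one after another. By Lemma \ref{tail}, the third
component $\mu_3(n;b_1,b_2)$ of $\mu(n,\phi)$ is therefore a bounded bilinear form in $(b_1,b_2)$. We extend
it bilinearly to all complex $b_1,b_2$.

Suppose that $\mu_3(\cdot;b_1,b_2)\in C^{0,\beta}(\bS^1)$ for all small real $b_1,b_2$. By the uniform
boundedness principle,
\begin{equation}\label{UB}
|\mu_3(n;b_1,b_2)-\mu_3(\tilde n;b_1,b_2)|\le C\|b_1\|_\infty\|b_2\|_\infty|n-\tilde n|^\beta .
\end{equation}
We will contradict this by taking $b_i(\theta)=c_i(\theta_1,\theta_2)$ and the unit normals $n_\tau$ in the
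direction of $(\tau,-1)$, for $\tau=0$ and $\tau=1/N$.

{\bf Step 3: A tilt by $1/N$ reverses the sign.} After a rescaling of $t$,
$D=(\partial_1-\tau\partial_t,\ \partial_2+\partial_t)$. The function
$\mathsf e=e^{2\pi iN(\theta_2-\tau\theta_1-t)}$ is periodic in $\theta$, and $D\mathsf e=0$. Hence
$V=(u_1,\mathsf eu_2,u_3)$, where the $u_i$ depend only on $(x,t)=(\theta_1,t)$. They solve the triangular
system on $\T\times(0,\infty)$, with $\nabla$ replaced by $(\partial_x-\tau\partial_t,\partial_t)$ and with
couplings
\[
c_1e^{2\pi iN\tau x}\quad\text{and}\quad c_2e^{-2\pi iN\tau x}.
\]
By Lemma \ref{tail}, $\mu_3(n_\tau)=\int\partial_tu_3$. For $\tau=1/N$ the couplings equal $c_1+O(1/N)$ and
$-c_2+O(1/N)$, because they are supported within $\delta/N$ of $x=0$ and $x=1/2$. The other coefficients
change by $O(1/N)$. Applying \eqref{expw} to the three equations in turn, we obtain
\begin{equation}\label{flip}
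\mu_3(n_{1/N})=-\mu_3(n_0)+O(1/N).
\end{equation}

{\bf Step 4: The size of $\mu_3(n_0)$.} Let $\tau=0$. Let $v$ solve $\dv(a^T\nabla v)=0$, with $v=0$ at
$t=0$ and $v=t+O(1)$. It is the sum of $t$, a corrector, and a finite-energy solution. Its flux through each
circle $\{t=\text{const}\}$ is the homogenized coefficient $\widehat a_{22}>0$. By the maximum principle,
$v>0$ and $u_1>0$. Testing the third equation with $v$ gives
\begin{equation}\label{mu3}
\widehat a_{22}\,\mu_3(n_0)=-\int c_2\nabla u_2\cdot\nabla v .
\end{equation}

For $F\in L^2$ with bounded support in $S_2$, let $w_F$ be the finite-energy solution of
$\dv(a\nabla w_F-F)=0$ that vanishes at $t=0$. By the second equation, \eqref{asym} and \eqref{expw},
\begin{align*}
\int\nabla u_2\cdot F&=-\int c_1\nabla u_1\cdot\nabla w_F\\
&=-KN^{-2\alpha}\ell(u_1)\ell(w_F)+O(N^{-\alpha-1/2})\|e^{-\gamma t}F\|_{L^2}.
\end{align*}
Consequently $-N^{2\alpha}u_2/(K\ell(u_1))$ converges as $N\to\infty$, in the norm
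$\|e^{\gamma t}\nabla\cdot\|_{L^2(S_2)}$. The limit $u_*$ solves $\dv(a^T\nabla u_*)=0$ in $S_2$, vanishes at
$t=0$, and satisfies $\int\nabla u_*\cdot F=\ell(w_F)$.

Given a nonzero $\psi\ge0$ in $C_c^\infty(S_2)$, take $F=(0,\int_t^\infty\psi)$. Then
$-\dv(a\nabla w_F)=\psi$, so $w_F>0$ and $\int u_*\psi=\ell(w_F)>0$. Thus $u_*>0$. From \eqref{mu3} and the
version of \eqref{asym} in $S_2$,
\[
\lim_{N\to\infty}N^{4\alpha}\,\widehat a_{22}\,\mu_3(n_0)=|K|^2\,\ell(u_1)\,\ell'(u_*)\,\ell'(v)>0 .
\]
Since $4\alpha<1$, \eqref{flip} now gives $|\mu_3(n_{1/N})-\mu_3(n_0)|\ge cN^{-4\alpha}$ for large $N$. As
$4\alpha<\beta$, this contradicts \eqref{UB}. So $\mu(\cdot,\phi)\notin C^{0,\beta}$ for some small real
$b_1,b_2$. On the unit circle, with $f=\phi$, we have $\overline f=\mu(\cdot,\phi)$.

{\bf Step 5: Neumann data and higher dimensions.} With $A$ and $\phi$ as just constructed, let
$\widetilde A=\mathsf J^TA^{-1}\mathsf J$, where $\mathsf J$ acts on the spatial index. It has the same
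sector angle as $A$. Let $g_{12}=\phi$, and let the other $g_{ij}$ vanish. Then
$\cR(\eta g)=\mathsf J^TD(\eta\phi)$.

The rotation $\mathsf J$ exchanges curl-free and divergence-free fields. By \eqref{char}, if $\cW_p$ is the
field of case (D) for $A$, then $\mathsf J^TA^*\cW_p$ is the field $\cW_{\tilde p}$ of case (N) for
$\widetilde A$, where $\tilde p=\mathsf J^T\widehat A^*p$. The two integrals in \eqref{dual} are then equal,
and $T_{12}\cdot\tilde p=-n\cdot\widehat A^*p$. Hence the Neumann data for $\widetilde A$ satisfy
\[
\nu_{12}(n,g)-\nu_{21}(n,g)=\mu(n,\phi),
\]
which is not in $C^{0,\beta}$.

Finally, for $d>2$ extend $A$ and $\widetilde A$ by the identity in the remaining directions. For
$n\in\R^2\times\{0\}$ the quantities $\mu$ and $\nu_{12}-\nu_{21}$ are unchanged, so the same examples apply.
\end{proof}

\begin{remark}\label{noL2}
The scalar coefficient $a$ of Step 1 has $\alpha<1/2$ for any $\vt_1>0$, provided $\omega$ is close to $\pi$.
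For this coefficient, Green's identity gives
\[
\widehat a_{22}\,\mu(n_0,\phi_1)=\int_\T\phi_1\;e_2\cdot a^T\nabla v(x,0)\,dx .
\]
The density is comparable to $|x-1/2|^{\alpha-1}$ near $x=1/2$, so it is not square integrable. Thus
$H^1(\T^d)$ cannot be replaced by $L^2(\T^d)$ in Theorem \ref{main}, however small $\vt>0$ is.
\end{remark}

\end{document}
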